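\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\upshape(\roman*)}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\uhp}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Egp}{\mathcal{E}}
\newcommand{\cone}{\mathcal{K}}
\newcommand{\rep}{\mathcal{R}}
\newcommand{\sing}{\mathfrak{S}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
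\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Missing curvatures in Eisenstein circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rickards and Stange showed that the curvatures in either bipartite half of a primitive Eisenstein circle packing have density one among the integers allowed modulo $4$. We prove that the number of exceptions up to $N$ is $O(N^{1-(\delta-1)/6+\varepsilon})$, where $\delta$ is the Hausdorff dimension of the limit set. We also show that $\delta>4/3$, so that there are $O(N^{17/18})$ exceptions; the experimental value of $\delta$ gives an exponent near $0.9313$. The same proof shows that a primitive Apollonian circle packing misses $O(N^{19/20})$ admissible integers up to $N$. The main tool is a large sieve inequality for shifted theta series of varying level. No spectral gap for the thin group is used.
\end{abstract}

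\maketitle

\section{Introduction}

A circle packing is \emph{integral} if all of its curvatures are integers, and one would like to know which integers occur. For Apollonian circle packings, it was conjectured that every large integer passing a congruence test is a curvature \cite{GLMWY,FS}. Sarnak \cite{Sar} observed that the curvatures of the circles tangent to a fixed circle are values of a shifted binary quadratic form. Building on this, Bourgain and Fuchs \cite{BF} proved that the curvatures have positive density, and Bourgain and Kontorovich \cite{BK} proved that the conjecture has $O(N^{1-\eta})$ exceptions up to $N$, for some $\eta>0$. Their theorem was extended to other packings by Zhang \cite{Zha} and by Fuchs, Stange and Zhang \cite{FSZ}. The conjecture itself is false, because reciprocity laws can exclude whole families $cn^2$ or $cn^4$ \cite{HKRS}.

Rickards and Stange \cite{RS} recently developed the corresponding theory over $\QQ(\sqrt{-3})$. They found the congruence obstructions and quadratic reciprocity obstructions for \emph{Eisenstein circle packings}, and deduced a density one theorem from \cite{FSZ}.

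None of these works gives a value for $\eta$, which depends on a spectral gap for the congruence covers of a thin group. The goal of this paper is to obtain an explicit saving that depends only on the dimension of the limit set. The definitions and results are collected in this introduction, and proved afterwards.

\subsection{Eisenstein circle packings}

We recall what we need from \cite[Section 1]{RS}. An Eisenstein circle packing is generated by a \emph{4-wheel}, which is a particular configuration of four circles, each tangent to the next in cyclic order. Their curvatures form an \emph{Eisenstein quadruple}: a row vector $v=(a,b,c,d)$ with
\[a^2+b^2+c^2+d^2=2(a+c)(b+d),\qquad a+b+c+d>0.\]
The rest of the packing is produced by four swaps $S_1,\dots,S_4$, each replacing one circle of the wheel. On curvatures, they act by
\[a\mapsto 2(b+d)-a,\quad b\mapsto 2(a+c)-b,\quad c\mapsto 2(b+d)-c,\quad d\mapsto 2(a+c)-d\]
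respectively, and they generate the swap group $\Egp\leq\GL(4,\ZZ)$. We allow a wheel to be listed in any of its eight cyclic orders. The packing is \emph{primitive} if its curvatures are integers with no common factor.

The tangency graph is bipartite, and its two halves are called \emph{moieties}. In a primitive packing, every wheel has one odd and one even curvature in each moiety, and all odd curvatures are congruent modulo $4$ \cite[Lemma 4.1, Proposition 1.24]{RS}.

\begin{definition}
Let $E$ be a primitive Eisenstein circle packing or one of its moieties. A positive integer is \emph{admissible} if it is even, or congruent modulo $4$ to the odd curvatures. It is \emph{missing} if it is admissible but is not the curvature of a circle in $E$.
\end{definition}

\begin{definition}
Let $\delta$ be the exponent of convergence of $\sum_{g\in\Egp}\|g\|^{-s}$.
\end{definition}

The group $\Egp$ acts on hyperbolic $3$-space as a geometrically finite reflection group, and $\delta$ is its critical exponent. By Sullivan's theorem \cite{Sul}, $\delta\leq2$ is also the Hausdorff dimension of the limit set of any Eisenstein circle packing.

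\subsection{Counting missing curvatures}

The density one theorem \cite[Theorem 1.27]{RS} says that $o(N)$ integers up to $N$ are missing. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $E$ be a primitive Eisenstein circle packing or one of its moieties. For every $\eps>0$, the number of missing integers up to $N$ is
\[O_{E,\eps}\bigl(N^{1-\frac{\delta-1}{6}+\eps}\bigr).\]
\end{theorem}

The experiments in \cite{RS} suggest that $\delta\approx1.4124$, which would make the exponent about $0.9313$. A weaker lower bound can be checked by hand.

\begin{proposition}\label{prop:delta}
We have $\delta>4/3$.
\end{proposition}

\begin{corollary}
There are $O_E(N^{17/18})$ missing integers up to $N$.
\end{corollary}

The method also applies to the original problem. For a primitive Apollonian circle packing, a positive integer is admissible if it is congruent modulo $24$ to a curvature. The dimension of the limit set is $\delta_{\mathrm{Ap}}=1.30568\ldots$ \cite{VW}.

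\begin{theorem}\label{thm:apollonian}
In a primitive Apollonian circle packing, the number of admissible integers up to $N$ that are not curvatures is $O(N^{1-(\delta_{\mathrm{Ap}}-1)/6+\eps})$ for every $\eps>0$. In particular, it is $O(N^{19/20})$.
\end{theorem}

\begin{remark}
Rickards and Stange conjecture that only finitely many missing integers lie outside their quadratic families \cite[Conjecture 1.34]{RS}. This would give the bound $O(N^{1/2})$, which is best possible whenever such a family is present. We prove neither the conjecture nor that bound.
\end{remark}

\subsection{Families of shifted quadratic forms}

As in \cite{BK}, we choose a family of circles of curvature at most $A$, and estimate the variance of the number of their neighbours having curvature $n$. There are about $A^\delta$ such circles, so a typical $n$ should be hit $A^{\delta-1}$ times. The most that a variance estimate can be expected to give is then an exceptional set of size $NA^{1-\delta}$. In \cite{BK,FSZ}, the curvatures in the family have size $N^{1/100}$. We reach the bound $N^{1+\eps}A^{1-\delta}$ with $A=N^{1/6}$, by means of three ingredients.

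The first is a large sieve inequality (Proposition~\ref{prop:sieve}), which is the source of the exponent $1/6$. All circles of curvature $a$ are combined into one modular form, whose level has size $a^2$. We bound the correlation of two such forms by pairing their product with a Poincar\'e series. This approach to shifted convolutions is due to Selberg \cite{Sel}, and estimating the norm of a Poincar\'e series by Weil's bound is classical; see \cite{DFI,GM} for related estimates that are uniform in the level.

The second is a family of nearly $A^\delta$ circles whose curvatures do not concentrate in residue classes, up to moduli as large as $A$ (Proposition~\ref{prop:family}). It comes from a free semigroup of nearly full exponent, in the spirit of \cite{BJ}, and a count of solutions to a quadratic congruence, similar to the one for modular hyperbolas in \cite{CG}.

The third is a high moment estimate for the tail of the singular series (Proposition~\ref{prop:tail}). As in \cite{MV}, only tuples of moduli with squarefull product contribute. This estimate requires only non-concentration, and it takes the place of the spectral gap.

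\subsection{Map of the paper}

Section~\ref{sec:lattices} attaches a lattice to each circle and defines the singular series. Sections~\ref{sec:growth} and~\ref{sec:congruences} construct the family of circles, proving Proposition~\ref{prop:delta} along the way. The large sieve is proved in Section~\ref{sec:theta} and converted to a variance estimate in Section~\ref{sec:variance}. Section~\ref{sec:localglobal} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:apollonian} treats Apollonian circle packings.

\section{Connection to lattices}\label{sec:lattices}

Let $\om=\frac{1+\sqrt{-3}}2$, $D=3$ and $\kappa=2$. (In Section~\ref{sec:apollonian} these become $i$, $4$ and $1$.) The ring $\OO=\ZZ[\om]$ has discriminant $-D$ and quadratic character $\chi$. For $\xi,\zeta\in\OO$, let $\det(\xi,\zeta)$ be the determinant of their coordinates in the basis $1,\om$.

Throughout, $N$ is large and
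\[A=N^{1/6}.\]
We write $e(x)=e^{2\pi ix}$, and $(m,n)$ for a greatest common divisor. The letter $\eps$ denotes an arbitrarily small positive number which may change from line to line. Implied constants may depend on $\eps$, on the packing, and on any parameters described as fixed. A positive integer is \emph{good} if it is squarefree and coprime to $6$.

We use three standard counts. There are $O(m^\eps)$ elements of $\OO$ of norm $m\geq1$. A plane lattice of covolume $V$, whose non-zero vectors have length at least $\lambda$, has $O(\rho^2/V+\rho/\lambda)$ non-zero vectors of length at most $\rho$. Finally, an ellipse of area $M$ centred at the origin contains $O(1+M/V)$ vectors that are part of a basis of this lattice.

\subsection{Proper lattices}

\begin{definition}
An element of $\OO$ is \emph{primitive} if it is not divisible by any rational prime. A sublattice $\La\subseteq\OO$ of finite index $\ell$ is \emph{proper} if the norms of its elements have no common factor. For $k\mid\ell$, put $\La^{(k)}=\La+(\ell/k)\OO$.
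\end{definition}

\begin{lemma}\label{lem:proper}
Let $\La$ be proper of index $\ell$, and let $k\mid\ell$.
\begin{enumerate}
\item The lattice $\La^{(k)}$ is proper of index $\ell/k$. If $(u,\ell)=k$, then $\La\cap u\OO=u\La^{(k)}$.
\item If $p\mid\ell$ and $z\in\La$, then $p\mid\Nm(z)$ if and only if $z\in p\OO$.
\item For a given primitive $z$, there are $O(k\ell^\eps)$ proper lattices $\La$ of index $\ell$ with $z\in\La^{(k)}$. In particular, there are $O(\ell^{1+\eps})$ proper lattices of index $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, some $z_0\in\La$ has norm coprime to $\ell$. Comparing indices gives $\La=\ZZ z_0+\ell\OO$. Thus $z\in\La$ exactly when the $\om$-coordinate of $z_0^{-1}z$ vanishes modulo $\ell$, and (i) and (ii) follow.

This identifies the proper lattices of index $\ell$ with the group $(\OO/\ell)^\times/(\ZZ/\ell)^\times$, of order $\ell\prod_{p\mid\ell}(1-\chi(p)/p)$. The map $\La\mapsto\La^{(k)}$ is reduction modulo $\ell/k$, so its fibres have size $O(k\ell^\eps)$. If a primitive $z$ lies in $\La^{(k)}$, then $\La^{(k)}=\ZZ z+(\ell/k)\OO$ by (ii). This proves (iii).
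\end{proof}

\subsection{Local densities}

Let $z$ be uniformly distributed among the elements of $\La\otimes\ZZ_p$ that are not divisible by $p$ in $\OO_p=\OO\otimes\ZZ_p$. Let $\sigma_{\La,p}$ be the density of $\Nm(z)$ with respect to the Haar probability measure on $\ZZ_p$. Put $2^*=8$, $3^*=9$, and $p^*=p$ for $p\geq5$.

\begin{lemma}\label{lem:local}
The function $\sigma_{\La,p}$ is constant on residue classes modulo $p^*$. Furthermore:
\begin{enumerate}
\item If $p\nmid\ell$, it does not depend on $\La$. If also $p\nmid D$, it is constant on classes modulo $p$, and each non-zero class has probability $1/(p+\chi(p))$. If instead $p\mid D$, its support is $(1+D\ZZ_p)\cup(p+pD\ZZ_p)$.
\item If $p\mid\ell$, then $\Nm(z)$ is uniform on a coset in $\ZZ_p^\times$ of $\mathcal N_p(\ell)=\Nm(\ZZ_p^\times+\ell\OO_p)$. This group contains the squares, and equals the group of squares if $p$ is odd.
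\end{enumerate}
\end{lemma}

\begin{proof}
If $p\nmid\ell$, then $\La\otimes\ZZ_p=\OO_p$. For $p\nmid D$, the norm form is non-degenerate modulo $p$ and takes each non-zero value $p-\chi(p)$ times, so Hensel's lemma applies. For $p\mid D$, the element $z$ is a unit or a uniformizer, and the norms of the units form the group $1+D\ZZ_p$. If $p\mid\ell$, then $z$ is uniform on $z_0(\ZZ_p^\times+\ell\OO_p)$.
\end{proof}

In particular, for $p\geq5$,
\begin{equation}\label{eqn:sigmabound}
|\sigma_{\La,p}(m)-1|\leq\frac{2(p,\ell m)}{p}.
\end{equation}

\begin{definition}\label{def:singular}
A \emph{random lattice} is a random proper lattice $\La$ of index $\ell=\kappa a$, where $a$ is a random integer in $[1,A]$. For good $q$, put
\[G_q(n)=\EE\Bigl[\sigma_{\La,2}(n+a)\,\sigma_{\La,3}(n+a)\prod_{p\mid q}\bigl(\sigma_{\La,p}(n+a)-1\bigr)\Bigr].\]
The \emph{singular series} of the random lattice is $\sing(n)=\sum_{q\leq A}G_q(n)$. Sums involving $G_q$ always run over good $q$.
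\end{definition}

\subsection{Tangent circles}

A primitive quadruple $v=(a,b,c,d)$ is in \emph{standard position} if $a\equiv b$ and $c\equiv d\pmod2$. This can always be arranged by exchanging $b$ and $d$ if necessary. For such $v$, put
\[f_v(x,y)=(a+d)x^2+2(b+d-c)xy+2(a+b)y^2.\]

\begin{proposition}\label{prop:tangent}
Let $v$ be a quadruple of a primitive packing, in standard position and with $a>0$.
\begin{enumerate}
\item There are $\xi,\zeta\in\OO$ with $f_v(x,y)=\Nm(x\xi+y\zeta)$ and $\det(\xi,\zeta)=\kappa a$, and the lattice $\La_v=\ZZ\xi+\ZZ\zeta$ is proper. The vector $(\Nm(\xi),\Tr(\bar\xi\zeta),\det(\xi,\zeta),\Nm(\zeta))$ is the image of $v$ under a fixed matrix in $\GL(4,\ZZ[\frac12])$.
\item If $z=x\xi+y\zeta\in\La_v$ is primitive, then
\[vU_{x,y}=(\Nm(z)-a,\ast,\ast,a)\]
is a quadruple of the packing in standard position, whose first circle is tangent to the first circle of $v$. Here $U_{x,y}\in\GL(4,\ZZ[\frac12])$ depends only on $x,y$, and has entries $O(x^2+y^2)$.
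\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Proposition 5.13]{RS}, the form $\phi(v)=[a+d,b+d-c,\frac{a+b}2]$ is primitive and positive definite of discriminant $-3a^2$, and its first coefficient is odd. Hence $f_v(x,y)=\phi(v)(x,2y)$ is primitive of discriminant $-3(2a)^2$. Such a form is obtained from the norm form of $\OO$ by an integral substitution of determinant $2a$ \cite[Proposition 7.9]{RS}. This gives (i), the last claim being clear from the formula for $f_v$.

If $z$ is primitive, then $(x,y)=1$, and $\Nm(z)$ is odd by Lemma~\ref{lem:proper}(ii). So $x$ is odd, and $x,2y$ form the first column of a matrix $\gamma\in\Gamma_0(2)$ with entries $O(|x|+|y|)$. By \cite[Proposition 5.16]{RS}, every $\Gamma_0(2)$-translate of $\phi(v)$ equals $\phi(v')$ for some $v'\in v\langle S_2,S_3,S_4\rangle$. For the translate by $\gamma$, the quadruple $v'$ has first entry $a$ and last entry $f_v(x,y)-a$. It depends linearly on $v$, invertibly over $\ZZ[\frac12]$. Listing $v'$ in reverse order gives (ii).
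\end{proof}

We fix one choice of $\xi,\zeta$ for each $v$.

\section{Eisenstein quadruples: Growth}\label{sec:growth}

\subsection{A free semigroup}

Consider the open cone
\[\cone=\{(a,b,c,d)\in\RR^4: b+d>a>c>0,\ b>d>0\}.\]
Writing $P=b+d$, define three matrices by
\[vM_1=(b,2P-a,d,c),\qquad vM_2=(b,2P-c,d,a),\qquad vM_3=(b,2P-c,d,2P-a).\]
These are $S_1$, $S_3$ and $S_1S_3$, each followed by a reordering of the wheel. A \emph{word} is a product of the $M_i$. Let $|v|$ be the sum of the absolute values of the entries of $v$, and let $\|\cdot\|$ be the corresponding operator norm.

\begin{lemma}\label{lem:cone}\leavevmode
\begin{enumerate}
\item The sets $\cone M_i$ are disjoint subsets of $\cone$, and $|vM_i|>|v|$ for $v\in\cone$.
\item Every primitive packing has a quadruple $v_0\in\cone$.
\item The sum of $\|W\|^{-s}$ over all words $W$ has exponent of convergence $\delta$.
\end{enumerate}
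\end{lemma}

\begin{proof}
The inclusions and the inequality in (i) are immediate. If $vM_i=(a',b',c',d')$, then $P=a'+c'$, and $i=3$ exactly when $d'>P$. Otherwise, $i=1$ exactly when $b'+d'<2P$. This proves (i). By cancelling final letters, it follows that distinct words take any $v\in\cone$ to distinct vectors.

For (ii), take any quadruple of the packing. The differences $a-c$ and $b-d$ are odd, and the sums $a+c$ and $b+d$ are positive by the Eisenstein equation. Reorder so that $a>c$, $b>d$ and $b+d\geq a+c$. The map $M_3$ preserves these inequalities, exchanges the two differences, and at least triples $b+d$. After enough iterations all entries are positive, and the quadruple lies in $\cone$.

Every word is an element of $\Egp$ followed by a reordering. Conversely, an element of $\Egp$ is an alternating product of non-trivial elements of the Klein four-groups $\langle S_1,S_3\rangle$ and $\langle S_2,S_4\rangle$, and the reordering in each $M_i$ exchanges these groups. Thus it is the product of an element of $\langle S_2,S_4\rangle$, a word, and a reordering. This proves (iii).
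\end{proof}

Fix $v_0$ as in (ii). A word maps a fixed neighbourhood of $v_0$ to vectors with positive entries, and so
\begin{equation}\label{eqn:norm}
\|W\|\asymp|v_0W|.
\end{equation}

\begin{lemma}\label{lem:code}
Let $1<\delta'<\delta$. There are a number $T>1$ and a set $\mathcal W$ of at least $T^{\delta'}$ words, each of norm at most $T$, such that for every $j$ the map $(W_1,\dots,W_j)\mapsto v_0W_1\cdots W_j$ is injective on $\mathcal W^j$.
\end{lemma}

\begin{proof}
Take $\delta'<\delta''<\delta$. The words with $|v_0W|\leq Z$ form a finite subtree of the ternary tree of all words. By Lemma~\ref{lem:cone}(iii), there are arbitrarily large $Z$ for which it has more than $Z^{\delta''}$ vertices. Let $\mathcal W$ consist of the words outside this subtree whose parent is inside it. Then $\#\mathcal W>Z^{\delta''}$, and its elements have norm $O(Z)$ by \eqref{eqn:norm}. None of them is a prefix of another, which gives the injectivity. Take $Z$ large.
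\end{proof}

\subsection{Proof of Proposition~\ref{prop:delta}}

Let $L(v)=-7a+50b+5c+56d$, so that $L(v)\asymp|v|$ on $\cone$. We have
\begin{align*}
L(vM_1)&=-50a+93b+56c+105d,\\
L(vM_2)&=56a+93b-50c+105d,\\
L(vM_3)&=-56a+205b-50c+217d.
\end{align*}
With weights $(c_1,c_2,c_3)=(0.27,0.16,0.048)$, it follows that on $\cone$,
\[\sum_ic_iL(vM_i)=-7.228a+49.83b+4.72c+55.566d\leq L(v).\]
Let $c_W$ be the product of the weights of the letters of $W$. Summing over words of length $j$, we get $\sum c_WL(v_0W)\leq L(v_0)$. On the other hand, $\sum_ic_i^{4/7}>0.4732+0.3509+0.1763=1.0004$. H\"older's inequality gives
\[1.0004^j\leq\sum c_W^{4/7}\leq L(v_0)^{4/7}\Bigl(\sum L(v_0W)^{-4/3}\Bigr)^{3/7}.\]
So the sum of $\|W\|^{-4/3}$ over words of length $j$ grows exponentially in $j$. As $\|W\|$ is at most exponential in $j$, the series in Lemma~\ref{lem:cone}(iii) diverges for some $s>4/3$.\qed

\section{Eisenstein quadruples: Congruences}\label{sec:congruences}

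Fix a moiety $E$, a parity, and numbers $1<\delta'<\delta$ and $0<\nu<10^{-3}$. Put $X=N^{4\nu}$. The goal of this section is the following.

\begin{proposition}\label{prop:family}
For large $N$, there is a random lattice $\La$ such that $\Nm(z)-a$ is a curvature in $E$ for every primitive $z\in\La$, and:
\begin{enumerate}
\item each value of $\La$ has probability $O(X^{27}A^{-\delta'})$;
\item for good $s\leq A$ and any $b$, we have $\PP(a\equiv b\bmod s)\ll N^\eps s^{-(\delta'-1)/2}$;
\item for admissible $n\in(N,2N]$ of the chosen parity, we have $\sum_{q\leq N^\nu}G_q(n)\gg1/\log N$.
\end{enumerate}
\end{proposition}

\subsection{A random circle}

Let $v$ be as in Proposition~\ref{prop:tangent}, with $|v|\leq N$. Choose a sign so that $\pm\Tr(\bar\xi\zeta)\geq0$. A \emph{step} from $v$ picks $(x,y)$ uniformly among the pairs with $1\leq x,\pm y\leq X$ for which $z=x\xi+y\zeta$ is primitive, and moves to $v'=vU_{x,y}$. We have
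\[\Nm(z)\geq\Nm(\xi)+\Nm(\zeta)\geq2|\xi\zeta|\geq\sqrt D\kappa a\geq2a.\]
Hence the new first entry $a'=\Nm(z)-a$ is positive, and
\begin{equation}\label{eqn:step}
a'\geq\tfrac12(\Nm(\xi)+\Nm(\zeta))\gg|v|,\qquad |v'|\ll X^2|v|.
\end{equation}

\begin{lemma}\label{lem:step}
There are $\gg N^{-\eps}X^2$ choices in a step. For good $q\leq N^\nu$, the law of $\Nm(z)$ modulo $72q$ is within $O(N^\eps q^2/X)$, in total variation, of the law with density $\prod_{p\mid6q}\sigma_{\La_v,p}$.
\end{lemma}

\begin{proof}
Fix a class of $(x,y)$ modulo $72q$ for which $z\notin p\OO$ for all $p\mid6q$. We detect primitivity by M\"obius inversion over squarefree integers $ku$ coprime to $6q$, where $k\mid\ell$ and $(u,\ell)=1$. By Lemma~\ref{lem:proper}(i), $z\in ku\OO$ exactly when $(x/u,y/u)$ lies in a certain sublattice of $\ZZ^2$ of index $k$. This holds for $X^2/(k(72qu)^2)+O(X/u)$ pairs in our class if $u\leq X$, and for none otherwise. The number of choices in the class is therefore
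\[\frac{X^2}{(72q)^2}\prod_{p\nmid6q}\Bigl(1-\frac{(p,\ell)}{p^2}\Bigr)+O(N^\eps X).\]
The main term does not depend on the class, and both claims follow.
\end{proof}

Take $T$ and $\mathcal W$ from Lemma~\ref{lem:code}, and let $J$ be maximal with $T^J\leq AX^{-11}$. Choose $W_1,\dots,W_J\in\mathcal W$ independently and uniformly. Reorder $v_0W_1\cdots W_J$ by a matrix $\Pi$, so that it is in standard position and its first circle lies in $E$ and has curvature $a_0$ of the chosen parity. Then take five steps. The result is
\[v=v_0W_1\cdots W_J\,\Pi\,U_1\cdots U_5,\]
and we let $\La=\La_v$. By \eqref{eqn:step}, the first entry $a$ of $v$ lies in $[1,A]$ for large $N$. Each step changes the moiety of the first circle, so the circles tangent to the first circle of $v$ lie in $E$. The first assertion of Proposition~\ref{prop:family} now follows from Proposition~\ref{prop:tangent}(ii).

There are $O(X^{10})$ possibilities for $\Pi$ and the five pairs $(x,y)$. Given the $W_i$, each has probability $O(N^\eps X^{-10})$ by Lemma~\ref{lem:step}. Hence, for any set $\mathcal V$ of quadruples,
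\begin{equation}\label{eqn:domination}
\PP(v\in\mathcal V)\ll N^\eps\sup_{U\in\GL(4,\ZZ[1/2])}\PP(v_0W_1\cdots W_JU\in\mathcal V).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:family}(i)]
The lattice $\La_v$ determines $a$. By \eqref{eqn:step}, its basis vectors $\xi,\zeta$ have norm $O(X^2a)$, so there are $O(X^2)$ possibilities for each. Thus $O(X^4)$ quadruples $v$ give the same lattice. By \eqref{eqn:domination}, each has probability $\ll N^\eps T^{-J\delta'}\ll N^\eps X^{22}A^{-\delta'}$.
\end{proof}

\subsection{Large moduli}

\begin{lemma}\label{lem:hermitian}
Let $s$ be good, and let
\[H(\xi,\zeta)=\lambda_1\Nm(\xi)+\lambda_2\Tr(\bar\xi\zeta)+\lambda_3\det(\xi,\zeta)+\lambda_4\Nm(\zeta),\]
where the $\lambda_i$ are integers with $\gcd(\lambda_1,\dots,\lambda_4,s)=1$. Uniformly in $H$ and $b$, the congruence $H(\xi,\zeta)\equiv b\pmod s$ has $O(s^{1/2+\eps})$ solutions in $\OO^2$ with $|\xi|,|\zeta|\ll s^{1/4}$.
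\end{lemma}

\begin{proof}
The polynomial $H(1,t+t^2\om)$ in $t$ has degree at most $4$, and is non-zero modulo each $p\mid s$. Suppose that $s$ has $r$ prime factors. As these are at least $5$, inclusion-exclusion shows that the value is coprime to $s$ for at least $5^{-r}Z-5^r$ integers $t\in[1,Z]$. So there is an $\eta\in\OO$ with $|\eta|\ll s^\eps$ and $(H(1,\eta),s)=1$.

Write $\zeta=\zeta'+\eta\xi$, and fix $\zeta'$ in one of $O(s^{1/2+\eps})$ ways. After dividing by $H(1,\eta)$, the congruence becomes $\Nm(\xi)+L(\xi)\equiv b'$, where $L\colon\OO\to\ZZ$ is linear. It suffices to show that this has $O(s^\eps)$ solutions in any disc of diameter $\rho=c_0s^{1/4}$, where $c_0$ is a small absolute constant. Translation changes only $L$ and $b'$, so we may assume that $0$ is a solution in the disc. Then $b'=0$.

For each solution $\xi=x+y\om$, the vector $(x,y,\Nm(\xi))$ lies in a fixed sublattice of $\ZZ^3$ of index $s$. The determinant of three such vectors is a multiple of $s$ of size $O(\rho^4)$, so it vanishes. If two solutions are linearly independent over $\RR$, it follows that all solutions satisfy one equation $k_0\Nm(\xi)+k_1x+k_2y=0$, with integers $k_i\ll s$ and $k_0\neq0$. Completing the square gives $\Nm(Dk_0\xi+\lambda)=\Nm(\lambda)$ for some $\lambda\in\OO$ of size $O(s)$. This has $O(s^\eps)$ solutions.

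Otherwise, the solutions are integer multiples of one $\xi_0\in\OO$. Two distinct non-zero solutions $j\xi_0$ and $j'\xi_0$ would give $s\mid jj'(j-j')\Nm(\xi_0)$. This is impossible, as that integer is non-zero and has absolute value at most $\rho^3<s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}(ii)]
Let $j$ be maximal with $T^j\leq s^{1/2}$. Then $j\leq J$, since $X^{11}\leq A^{1/2}$. Apply \eqref{eqn:domination} and condition on $W_{j+1},\dots,W_J$. The condition $a\equiv b$ becomes a linear congruence for $v_j=v_0W_1\cdots W_j$, whose coefficients are not all divisible by any prime factor of $s$.

The quadruple $v_j$ has positive entries of size $O(s^{1/2})$, and one of two reorderings puts it in standard position. By Proposition~\ref{prop:tangent}(i) and Lemma~\ref{lem:hermitian}, the congruence holds for $O(s^{1/2+\eps})$ values of $v_j$. But $v_j$ is uniformly distributed on $\gg s^{\delta'/2}$ values.
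\end{proof}

\subsection{Small moduli}

Define the \emph{state at $p$} of a quadruple $v$ to be the pair $(a\bmod p^*,\sigma_{\La_v,p})$. Consider a step with $m=\Nm(z)$. Then $a'=m-a$, and $m=f_{v'}(1,0)$ is a norm from $\La_{v'}$. Also $(m,\kappa a)=1$ by Lemma~\ref{lem:proper}(ii), and hence $(m,\kappa a')=1$. By Lemma~\ref{lem:local}, the new density is the one from part (i) if $p\nmid\kappa a'$, and is uniform on $m\mathcal N_p(\kappa a')$ otherwise. So the new state is determined by $a$ and $m$ modulo $p^*$.

Drawing $m$ with the density of the current state therefore defines a finite Markov chain for each $p$. Start it from the state of $v_0W_1\cdots W_J\Pi$, and let $a_0,a_1,\ldots$ be the successive residues. Put
\[\pi_p(n)=p^*\,\PP(a_6\equiv n\bmod p^*),\]
which is a function of the starting state. It is also the mean value at $n+a_5$ of the density of the fifth state.

\begin{lemma}\label{lem:chain}
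For $p\geq5$ and any starting state, $\pi_p(n)>0$ and $\pi_p(n)=1+O((p,n)/p^2)$.
\end{lemma}

\begin{proof}
The states are the non-zero residues, together with two states above $0$. From $a\neq0$, the chain moves to each residue $a'\neq-a$ with probability $1/(p+\chi(p))$. From a state above $0$, it moves uniformly to the non-zero squares, or uniformly to the non-squares. Thus $a_1,\dots,a_5$ can all be non-zero with $a_5\neq-n$, and so $\pi_p(n)>0$.

After two moves from any state, the law is within $O(1/p)$ of the uniform law on non-zero residues. Two copies of the chain can therefore be coupled to agree after six moves with probability $1-O(p^{-3})$. So we may assume that $a_0$ is uniform on the non-zero residues. The chain commutes with multiplication by $\mathbb F_p^\times$, so $a_6$ then takes all non-zero values with equal probability. Finally, $z_j=\PP(a_j=0)$ satisfies $z_{j+1}=(1-z_j)/(p+\chi(p))$, whence $z_6=1/p+O(p^{-2})$. The estimate follows.
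\end{proof}

\begin{lemma}\label{lem:twothree}
If $n$ is admissible and has the chosen parity, then $\pi_2(n)>0$ and $\pi_3(n)>0$.
\end{lemma}

\begin{proof}
Modulo $3$, the move $a\to1-a$ is always possible, and so is $a\to-a$ if $a\neq0$. The moves are thus $0\leftrightarrow1\leftrightarrow2$ and $2\to2$, so $a_5$ can take any value modulo $3$. Choose $a_5\equiv1-n\pmod3$. Every state has positive density on $1+3\ZZ_3$, so $\pi_3(n)>0$.

Modulo $8$, a move can be reversed by drawing the same $m$ again, so it suffices to arrange $a_2\equiv n$. If $a$ is odd, then $\mathcal N_2(2a)$ contains $\Nm(-1+2\om)=3$ and $\Nm(1+2\om)=7$, so it equals $\ZZ_2^\times$. Hence the chain can move from an odd residue to any even residue. This settles the case of even $n$, where $a_1$ is odd. If $n$ is odd, then $n\equiv a_0\pmod4$. Move to $a_1\equiv2\pmod4$. As $\mathcal N_2(2a_1)$ contains $\Nm(1+4\om)=21$, both $a_2\equiv a_0$ and $a_2\equiv a_0+4\pmod8$ are possible.
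\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}(iii)]
By Lemma~\ref{lem:step}, the five steps can be coupled with independent chains at the primes dividing $6q$, with failure probability $O(N^\eps q^2/X)$. Therefore
\[G_q(n)=\EE\Bigl[\pi_2(n)\pi_3(n)\prod_{p\mid q}(\pi_p(n)-1)\Bigr]+O(N^\eps q^2/X),\]
where the expectation is over $W_1,\dots,W_J$. The product is $O(q^{\eps-2}(q,n))$ by Lemma~\ref{lem:chain}. Summing over $q\leq N^\nu$ and completing the sum gives
\[\sum_{q\leq N^\nu}G_q(n)=\EE\prod_p\pi_p(n)+O(N^{\eps-\nu}).\]
For each $p$, the number $\pi_p(n)$ is positive and has finitely many possible values. By Lemma~\ref{lem:chain}, the product is $\gg(\varphi(n)/n)^{O(1)}\gg1/\log N$.
\end{proof}

\section{Theta series}\label{sec:theta}

Write $\tau=x+iy\in\uhp$ and $d\mu=y^{-2}dx\,dy$. Let $\mathcal F$ be the standard fundamental domain of $\Gamma=\SL(2,\ZZ)$. For a lattice $L\subseteq\OO$, let $\Theta_L(\tau)=\sum_{z\in L}e(\Nm(z)\tau)$. For a proper lattice $\La$ of index $\ell$, Lemma~\ref{lem:proper} gives
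\[\vartheta_\La(\tau):=\sum_{\substack{z\in\La\\(\Nm(z),\ell)=1}}e(\Nm(z)\tau)=\sum_{k\mid\ell}\mu(k)\Theta_{k\La^{(k)}}(\tau).\]
The theta series of a primitive positive definite binary form of discriminant $-Dj^2$ is a modular form of weight one and character $\chi$ on $\Gamma_0(Dj^2)$ \cite[Chapter 10]{Iwa}. Since $\Theta_{kL}(\tau)=\Theta_L(k^2\tau)$, the function $\vartheta_\La$ is such a form on $\Gamma_0(\Delta)$, where $\Delta=D\ell^2$.

\subsection{Expansions at the cusps}

For a form $F$ of weight one and $\gamma=\left(\begin{smallmatrix}r&\ast\\q&d\end{smallmatrix}\right)\in\Gamma$, let $F_\gamma(\tau)$ be $(q\tau+d)^{-1}F(\gamma\tau)$ with its constant term removed.

If $L$ has index $j$ in $\OO$, its dual under $\Tr(z\bar w)$ is $L^*=(j\sqrt{-D})^{-1}L$. For $q>0$ we have $\gamma\tau=\frac rq-\frac1{q(q\tau+d)}$, and Poisson summation on the cosets of $qL$ gives
\begin{equation}\label{eqn:poisson}
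\frac{\Theta_L(\gamma\tau)}{q\tau+d}=\frac{-i}{qj\sqrt D}\sum_{w\in L^*}\mathcal G(w)\,e\Bigl(\Nm(w)\Bigl(\tau+\frac dq\Bigr)\Bigr),\qquad
\mathcal G(w)=\sum_{z\in L/qL}e\Bigl(\frac{r\Nm(z)+\Tr(z\bar w)}q\Bigr).
\end{equation}
Expanding the square, we have the usual bound
\begin{equation}\label{eqn:gauss}
|\mathcal G(w)|^2\leq q^2\,\#\{z\in L/qL:\Tr(z\bar L)\subseteq q\ZZ\}.
\end{equation}

\begin{lemma}\label{lem:cusp}
Let $F=\sum_\La\alpha_\La\vartheta_\La$, the sum being over proper lattices of index $\ell$. For $\tau\in\mathcal F$,
\[\mathcal J_F(\tau):=y\sum_{\gamma\in\Gamma_0(\Delta)\backslash\Gamma}|F_\gamma(\tau)|^2\ll\ell^{1+\eps}\,y^{1/2}e^{-y/\Delta}\sum_\La|\alpha_\La|^2.\]
\end{lemma}

\begin{proof}
By Cauchy's inequality, we may fix $k\mid\ell$ and replace $F$ by $\sum_\La\alpha_\La\Theta_{k\La^{(k)}}$. The sum $\sum_\gamma|F_\gamma|^2$ is subharmonic and has period $1$ in $x$. Averaging over a Euclidean disc of radius $1/2$, it suffices to prove that for $y\geq1/4$,
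\begin{equation}\label{eqn:average}
\sum_\gamma\frac1\Delta\int_0^\Delta|F_\gamma(x+iy)|^2dx\ll\ell^{1+\eps}y^{-1/2}e^{-y/\Delta}\sum_\La|\alpha_\La|^2.
\end{equation}

Choose a coset representative $\gamma$ with $q>0$, and put $t=(q,k^2)$. The lattice $L=k\La^{(k)}$ has index $k\ell$. The Gram matrix of the trace form on $L$ has elementary divisors $k^2,\Delta$ or $2k^2,\Delta/2$, so \eqref{eqn:gauss} gives $|\mathcal G(w)|^2\leq2q^2t(q,\Delta)$. Also, $\Nm(z)\bmod q$ is invariant under translation by $(q/t)L$, so $\mathcal G(w)=0$ unless $w\in tL^*$. Hence
\[(\Theta_L)_\gamma(\tau)=\sum_{0\neq w\in\La^{(k)}}\rho_\La(w)\,e\Bigl(\frac{t^2\Nm(w)\tau}\Delta\Bigr),\qquad|\rho_\La(w)|^2\leq\frac{2t(q,\Delta)}{k^2\Delta}.\]
By Parseval's identity, the term of $\gamma$ in \eqref{eqn:average} equals
\[\sum_{m\geq1}e^{-4\pi t^2my/\Delta}\,\Bigl|\sum_{\Nm(w)=m}\ \sum_{\La:\,w\in\La^{(k)}}\alpha_\La\rho_\La(w)\Bigr|^2.\]
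There are $O(m^\eps)$ values of $w$ for each $m$. Write $w=uw_0$ with $w_0$ primitive, and let $s=(u,\ell/k)$. By Lemma~\ref{lem:proper}, $w\in\La^{(k)}$ is equivalent to $w_0\in\La^{(ks)}$, which holds for $O(ks\ell^\eps)$ lattices $\La$. Applying Cauchy's inequality in $w$ and then in $\La$, the last display is
\[\ll\ell^\eps e^{-y/\Delta}\,\frac{t(q,\Delta)}{k^2\Delta}\sum_\La|\alpha_\La|^2\sum_{s\mid\ell/k}ks\sum_{0\neq w\in ts\La^{(ks)}}e^{-\Nm(w)y/\Delta}.\]
The lattice $ts\La^{(ks)}$ has index $t^2s\ell/k$, and its non-zero vectors have length at least $ts$. The innermost sum is therefore
\[\ll\frac{k\Delta}{t^2s\ell y}+\frac{(\Delta/y)^{1/2}}{ts}\ll\frac{k\ell}{ts\,y^{1/2}}.\]
So the term of $\gamma$ is at most a constant times $(q,\Delta)/\Delta$ times the right side of \eqref{eqn:average}. To finish, note that
\[\sum_\gamma(q,\Delta)\leq\sum_{g\mid\Delta}g\,[\Gamma_0(g):\Gamma_0(\Delta)]\ll\Delta^{1+\eps}.\qedhere\]
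\end{proof}

We remove the constant terms by a truncation of the kind used in the Maass--Selberg relations.

\begin{definition}
Define $F^\circ$ almost everywhere on $\uhp$ by $F^\circ(\gamma\tau)=(q\tau+d)F_\gamma(\tau)$, for $\tau\in\mathcal F$ and $\gamma\in\Gamma$.
\end{definition}

This function is not continuous, but it transforms under $\Gamma_0(\Delta)$ in the same way as $F$.

\subsection{Poincar\'e series}

\begin{lemma}\label{lem:poincare}
Let $\Phi\in L^2(\Gamma_0(Q)\backslash\uhp,d\mu)$, let $h\neq0$ be an integer, and let $M\geq1$. If $\psi\ll1$ is a real measurable function supported on $[1/M,2/M]$, then
\[\int_0^\infty\!\!\int_0^1\Phi(\tau)\psi(y)e(-hx)\,d\mu\ll\|\Phi\|_2\bigl(M^{1/2}+M^{3/4+\eps}|h|^{1/4}Q^{-1/2}\bigr).\]
\end{lemma}

\begin{proof}
The integral is the inner product of $\Phi$ with
\[P(\tau)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(Q)}\psi(\Im\gamma\tau)\,e(h\Re\gamma\tau).\]
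Unfold one copy of $P$ in $\|P\|_2^2$, and group the terms of the other by the lower left entry $c$ of $\gamma$. This gives
\[\|P\|_2^2\ll M+\sum_{c>0,\ Q\mid c}|S(h,h;c)|\int_\uhp\Bigl|\psi(y)\,\psi\Bigl(\frac y{c^2|\tau|^2}\Bigr)\Bigr|\,d\mu,\]
where $S(h,h;c)$ is a Kloosterman sum. The integrand vanishes unless $c^2|\tau|^2\leq2$. So only $c\leq2M$ contribute, and the integral is $O(M/c)$. Weil's bound $S(h,h;c)\ll(h,c)^{1/2}c^{1/2+\eps}$ \cite[Corollary 11.12]{IK} now yields $\|P\|_2^2\ll M+M^{3/2+\eps}|h|^{1/2}/Q$. Apply Cauchy's inequality.
\end{proof}

\subsection{The large sieve}

For a function $H$ on $\uhp$ of period $1$, put
\[\|H\|_N^2=\int_{1/N}^{2/N}\!\int_0^1|H(x+iy)|^2\,dx\,\frac{dy}y.\]

\begin{proposition}\label{prop:sieve}
Let $1\leq B\leq N^{1/6}$, and let $u\leq N^{1/3}$ be a positive integer. For each $a\in[B,2B)$ coprime to $u$, let $F_a=\sum\alpha_\La\vartheta_\La$, the sum being over proper lattices of index $\kappa a$. Then
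\[\Bigl\|\sum_ae(-a\tau)F_a^\circ(u^2\tau)\Bigr\|_N^2\ll\frac{N^{1+\eps}}{u^2B}\sum_\La|\alpha_\La|^2.\]
\end{proposition}

\begin{proof}
Let $\beta_a$ be the $\ell^2$ norm of the coefficients $\alpha_\La$ in $F_a$, and let $M=N/u^2\geq B^2$. Expand the square. Since $F_a^\circ(u^2\tau)$ has period $u^{-2}$, the pair $a,a'$ contributes nothing unless $h=(a-a')/u^2$ is an integer. In that case, replacing $u^2\tau$ by $\tau$, it contributes
\[I(a,a')=\int_0^\infty\!\!\int_0^1\Phi(\tau)\psi(y)e(-hx)\,d\mu,\qquad\Phi=yF_a^\circ\overline{F_{a'}^\circ},\]
where $\psi(y)=e^{2\pi(a+a')y/u^2}\ll1$ on $[1/M,2/M]$, and $\psi=0$ elsewhere. Let $\Delta,\Delta'\asymp B^2$ be the two levels.

Suppose that $a=a'$. Given $\tau\in\mathcal F$ and a coset of $\Gamma_0(\Delta)$, consider the matrices $\gamma$ in this coset with $\Im\gamma\tau\geq1/M$. Their bottom rows are coprime pairs lying in a lattice of index $\Delta$ and in an ellipse of area $\pi M$. Up to $\Gamma_\infty$, there are $O(1+M/\Delta)$ of them. By Lemma~\ref{lem:cusp},
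\[I(a,a)\ll\frac M{B^2}\int_{\mathcal F}\mathcal J_{F_a}\,d\mu\ll\frac{N^{1+\eps}}{u^2B}\beta_a^2.\]

Now suppose that $a\neq a'$. The function $\Phi$ is invariant under $\Gamma_0(Q)=\Gamma_0(\Delta)\cap\Gamma_0(\Delta')$, where $Q\asymp B^4/(a,a')^2$. A coset of $\Gamma_0(Q)$ is determined by the corresponding cosets of the two larger groups. Lemma~\ref{lem:cusp} therefore gives
\[\|\Phi\|_2^2\leq\int_{\mathcal F}\mathcal J_{F_a}\mathcal J_{F_{a'}}\,d\mu\ll B^{2+\eps}\beta_a^2\beta_{a'}^2\int_{1/2}^\infty e^{-y/\Delta}\frac{dy}y\ll B^{2+\eps}\beta_a^2\beta_{a'}^2.\]
Since $|h|\leq B$ and $M\leq N$, Lemma~\ref{lem:poincare} shows that
\[I(a,a')\ll N^\eps\bigl(BN^{1/2}+B^{-3/4}N^{3/4}\bigr)\,(a,a')\,(\beta_a^2+\beta_{a'}^2).\]
For fixed $a$ and $g\mid a$, we have $(g,u)=1$, so there are $O(B/(gu^2))$ values $a'\neq a$ with $g\mid a'$ and $a'\equiv a\pmod{u^2}$. The off-diagonal terms thus total
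\[\ll N^\eps u^{-2}\bigl(B^2N^{1/2}+B^{1/4}N^{3/4}\bigr)\sum_a\beta_a^2.\]
Both terms in the bracket are at most $N/B$, because $B\leq N^{1/6}$.
\end{proof}

\section{The variance}\label{sec:variance}

Let $\La$ be any random lattice. Put
\[c_\ell=\frac{2\pi\varphi(\ell)}{\ell^2\sqrt D}\gg\ell^{-1-\eps},\qquad w_\ell=\prod_{p\nmid\ell}(1-p^{-2})^{-1}\leq2,\]
and define the normalized representation number
\[\rep(n)=\EE\Bigl[\frac{w_\ell}{c_\ell}\,\#\{z\in\La\text{ primitive}:\Nm(z)=n+a\}\Bigr].\]

\begin{theorem}\label{thm:variance}
If each value of $\La$ has probability at most $\beta$, then
\[\sum_{N<n\leq2N}|\rep(n)-\sing(n)|^2\ll N^{1+\eps}A\beta.\]
\end{theorem}

By Lemma~\ref{lem:proper}(iii), we have
\begin{equation}\label{eqn:atom}
A^{-1}\leq\max_b\PP(a=b)\ll N^\eps A\beta.
\end{equation}
So error terms of size $N^{1+\eps}/A$ are acceptable in the proof.

\subsection{The constant terms}

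For $\theta\in\QQ$, let $S_\La(\theta)$ be the mean value of $e(\theta\Nm(z))$ over the $z\in\La$ with $(\Nm(z),\ell)=1$.

\begin{lemma}\label{lem:expsum}
If $(r,q)=1$, then $S_\La(r/q)\ll q^{\eps-1}(q,\ell)^{1/2}$. For fixed $q$, only $O(q^\eps)$ different functions $r\mapsto S_\La(r/q)$ arise as $\La$ ranges over all proper lattices.
\end{lemma}

\begin{proof}
The mean factors over the prime powers $p^j$ exactly dividing $q$. If $p\nmid\ell$, the factor is independent of $\La$, and is $O(p^{-j})$ by \eqref{eqn:gauss} with $L=\OO$. If $p\mid\ell$, it is a Fourier coefficient of the density in Lemma~\ref{lem:local}(ii), for which there are $O(1)$ possibilities. It vanishes unless $p^j\mid p^*$, and is $O(p^{-1/2})$ by the evaluation of quadratic Gauss sums.
\end{proof}

For $\theta=r/q$ in lowest terms, let $\Omega(\theta)$ be the union of the tiles $\gamma\mathcal F$ with $\gamma\infty=\theta$. Up to a null set, these regions are disjoint and cover the strip $0<y<\sqrt3/2$. Since $\Im\gamma^{-1}\tau=y/|q\tau-r|^2$, we have
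\begin{equation}\label{eqn:ford}
\{\tau:|q\tau-r|^2<y\}\subseteq\Omega(\theta)\subseteq\{\tau:|q\tau-r|^2<2y\}.
\end{equation}
The term $w=0$ of \eqref{eqn:poisson} shows that
\begin{equation}\label{eqn:constant}
\vartheta_\La(\tau)-\vartheta_\La^\circ(\tau)=\frac{i\,c_\ell S_\La(\theta)}{2\pi(\tau-\theta)}\qquad\text{for }\tau\in\Omega(\theta).
\end{equation}

\subsection{Removing primitivity}

Let $\mathcal Q\subset\QQ/\ZZ$ be the set of fractions whose denominator $q$ satisfies $q/(q,72)\leq A$. It contains every fraction of denominator at most $A$, and none of denominator above $72A$. For $u\geq1$, define
\begin{gather*}
\rep_u(n)=\EE\Bigl[1_{(u,\ell)=1}\frac{w_\ell}{c_\ell}\,\#\{z\in\La:(\Nm(z),\ell)=1,\ u^2\Nm(z)=n+a\}\Bigr],\\
g_u(\theta)=\EE\bigl[1_{(u,\ell)=1}w_\ell S_\La(u^2\theta)e(-a\theta)\bigr],\qquad\sing_u(n)=u^{-2}\sum_{\theta\in\mathcal Q}g_u(\theta)e(-n\theta).
\end{gather*}
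For $n\geq1$, we claim that
\begin{equation}\label{eqn:mobius}
\rep(n)=\sum_u\mu(u)\rep_u(n),\qquad\sing(n)=\sum_u\mu(u)\sing_u(n).
\end{equation}
The first identity is M\"obius inversion, using Lemma~\ref{lem:proper}. In the same way, the mean value of $e(\theta\Nm(z))$ over primitive $z\in\La$ is $w_\ell\sum_{(u,\ell)=1}\mu(u)u^{-2}S_\La(u^2\theta)$. This mean value is the Fourier coefficient at $\theta$ of the product of the local laws with densities $\sigma_{\La,p}$. By Lemma~\ref{lem:local}, it vanishes unless the denominator of $\theta$ is a divisor of $72$ times a good integer $q$. By Fourier inversion, the fractions with a given $q$ together produce $G_q(n)$. This proves the second identity.

\begin{lemma}\label{lem:oneu}
For $u\leq A^2$, we have $\sum_{N<n\leq2N}|\rep_u(n)-\sing_u(n)|^2\ll N^{1+\eps}A\beta u^{-2}$.
\end{lemma}

\begin{proof}
Define $F_a$ using the coefficients $\alpha_\La=1_{(u,\ell)=1}w_\ell c_\ell^{-1}\PP(\La)$. Then
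\[H(\tau):=\sum_{n\in\ZZ}\rep_u(n)e(n\tau)=\sum_ae(-a\tau)F_a(u^2\tau).\]
Let $H^\circ$ be the same sum with $F_a^\circ$ in place of $F_a$. The lattices with $a\in[B,2B)$ have $\sum|\alpha_\La|^2\ll N^\eps B^2\beta$. Applying Proposition~\ref{prop:sieve} in dyadic ranges gives
\begin{equation}\label{eqn:minor}
\|H^\circ\|_N^2\ll N^{1+\eps}A\beta u^{-2}.
\end{equation}

Next, let $\rho=\frac12(72A)^{-2}$, and define functions of period $1$ on the strip $1/N\leq y\leq2/N$ by
\[K=\sum_{\theta\in\mathcal Q+\ZZ}P_\theta\,1_{|x-\theta|<\rho},\qquad K'=\sum_{\theta\in\QQ}P_\theta\,1_{u^2\tau\in\Omega(u^2\theta)},\qquad\text{where}\quad P_\theta(\tau)=\frac{i\,g_u(\theta)}{2\pi u^2(\tau-\theta)}.\]
Each sum has at most one non-zero term at almost every point. By \eqref{eqn:constant} and the estimate $e(-a\tau)=e(-a\theta)+O(A|\tau-\theta|)$, we have
\begin{equation}\label{eqn:HK}
H-H^\circ=K'+O(Au^{-2}).
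\end{equation}
To bound $\|K-K'\|_N^2$, it suffices to sum, over $\theta\in\QQ/\ZZ$, the integral of $|P_\theta|^2$ over the set where $P_\theta$ occurs in exactly one of $K$ and $K'$. Let $q$ be the denominator of $\theta$, and let $q'=q/(q,u^2)$ be that of $u^2\theta$.

If $\theta\in\mathcal Q$, then $|\tau-\theta|\geq\min(\rho,(uq'\sqrt N)^{-1})$ on this set, by \eqref{eqn:ford}. Also $|g_u(\theta)|^2\ll N^\eps/q'$ by Lemma~\ref{lem:expsum}. So $\theta$ contributes
\[\ll u^{-4}|g_u(\theta)|^2(A^2+uq'\sqrt N)\ll u^{-3}N^{1/2+\eps}.\]
There are $O(A^2)$ such fractions, for a total of $O(u^{-3}N^{1+\eps}/A)$.

If $\theta\notin\mathcal Q$, then $q>A$. The contribution is $O(Nu^{-4}|g_u(\theta)|^2)$, and by \eqref{eqn:ford} it vanishes unless $q'\ll\sqrt N$. Fix $q$, and divide the lattices into $O(N^\eps)$ classes according to $(q',\ell)$ and the function $r\mapsto S_\La(r/q')$. Within a class, the factor $S_\La(u^2r/q)$ can be taken out of the expectation. Apply Cauchy's inequality over the classes, and then Parseval's identity modulo $q$. Distinct values of $a$ are distinct modulo $q$, so we obtain
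\[\sum_{\substack{r\bmod q\\(r,q)=1}}|g_u(r/q)|^2\ll N^\eps\frac q{q'^2}\sum_{b\leq A}(q',\kappa b)\,\PP(a=b)^2.\]
Now $q/q'$ divides $u^2$, and $\sum_{q'\ll\sqrt N}(q',\kappa b)/q'\ll N^\eps$. By \eqref{eqn:atom}, the sum of the last display over $q$ is $O(N^\eps u^2A\beta)$. Combining both cases with \eqref{eqn:minor} and \eqref{eqn:HK}, we conclude that
\[\|H-K\|_N^2\ll N^{1+\eps}A\beta u^{-2}.\]

Finally, for $n>0$, the residue theorem and an integration by parts give
\[\int_{-\rho}^\rho\frac{i\,e(-nx)}{2\pi(x+iy)}\,dx=e^{-2\pi ny}+O\Bigl(\frac1{n\rho}\Bigr).\]
For $N<n\leq2N$, the $n$th Fourier coefficient of $H-K$ in $x$ is therefore
\[e^{-2\pi ny}(\rep_u(n)-\sing_u(n))+O(u^{-2}A^4/N).\]
Since $e^{-2\pi ny}\gg1$ and $A^4/N=A^{-2}$, the lemma follows from Bessel's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variance}]
Use \eqref{eqn:mobius}. The terms with $u\leq A^2$ are handled by Lemma~\ref{lem:oneu} and the triangle inequality in $\ell^2$.

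Let $Z(n)=\sum_{u>A^2}\rep_u(n)$. For $N<n\leq2N$, the divisor bound gives $Z(n)\ll N^\eps A$. Counting lattice points,
\[\sum_{N<n\leq2N}Z(n)\ll N^\eps\sum_{A^2<u\leq\sqrt{3N}}\Bigl(\frac N{u^2}+\frac{A\sqrt N}u\Bigr)\ll\frac{N^{1+\eps}}{A^2}.\]
Hence $\sum Z(n)^2\ll N^{1+\eps}/A$.

The $O(A^2)$ points of $\mathcal Q$ are $(72A)^{-2}$-spaced, and $|g_u|\leq2$. The classical large sieve \cite[Theorem 7.7]{IK} gives $\sum_{N<n\leq2N}|\sing_u(n)|^2\ll u^{-4}NA^2$. So $\sum_{u>A^2}\mu(u)\sing_u$ has squared $\ell^2$ norm $O(N/A^2)$. Both errors are acceptable by \eqref{eqn:atom}.
\end{proof}

\section{The singular series and quantitative local-global}\label{sec:localglobal}

It remains to control the moduli between $N^\nu$ and $A$ in the singular series.

\begin{proposition}\label{prop:tail}
Fix $\nu>0$ and $0<c\leq1$. Let $\La$ be a random lattice such that $\PP(a\equiv b\bmod s)\ll N^\eps s^{-c}$ for all $b$ and all good $s\leq A$. Then
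\[\sum_{N^\nu<q\leq A}G_q(n)\ll(\log N)^{-2}\]
for all but $O(N^{1+\eps}A^{-2c})$ positive integers $n\leq2N$.
\end{proposition}

\begin{proof}
By \eqref{eqn:sigmabound}, we have $|G_q(n)|\ll q^{\eps-1}\EE[(q,a(n+a))]$. For good $t$, the condition $t\mid a(n+a)$ confines $a$ to $O(t^\eps)$ classes modulo $t$. Hence, for $1\leq n\leq N$ and good $s\leq A$,
\begin{equation}\label{eqn:spread}
\sum_{q\leq A,\ s\mid q}|G_q(n)|\ll\frac{N^\eps}s\,\EE[(s,a(n+a))]\leq\frac{N^\eps}s\sum_{t\mid s}t\,\PP\bigl(t\mid a(n+a)\bigr)\ll N^\eps s^{-c}.
\end{equation}

Let $N^\nu\leq Y\leq A$, and let $V(n)$ be the sum of $G_q(n)$ over $Y<q\leq\min(2Y,A)$. Take $k$ maximal with $Y^{2k}\leq N$. Then $k\leq1/\nu$, and $Y^k\geq N^{1/2}/Y\geq A^2$. We claim that
\begin{equation}\label{eqn:moment}
\sum_{1\leq n\leq2N}V(n)^{2k}\ll N^{1+\eps}Y^{-kc}.
\end{equation}
Granting this, $|V(n)|\leq(\log N)^{-3}$ with $O(N^{1+\eps}A^{-2c})$ exceptions, and the proposition follows by summing over dyadic values of $Y$.

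To prove \eqref{eqn:moment}, put $N'=72\cdot4^kN$. Insert the weight $(\sin(\pi n/N')/(\pi n/N'))^2$, which is $\gg1$ on our range, and extend the sum to $\ZZ$. By Poisson summation, the weighted sum of a function with period at most $N'$ is exactly $N'$ times its mean value. This applies to each term $G_{q_1}\cdots G_{q_{2k}}$ in the expansion of $V^{2k}$.

The function $\sigma_{\La,p}-1$ has mean zero. By the Chinese remainder theorem, the term therefore has mean zero if some prime divides exactly one $q_i$. Otherwise $q_1\cdots q_{2k}$ is squarefull, and the term has period at most $72(2Y)^k\leq N$. So the left side of \eqref{eqn:moment} is
\[\ll\sum_{1\leq n\leq N}\ \sum_{q_1\cdots q_{2k}\text{ squarefull}}\ \prod_{i=1}^{2k}|G_{q_i}(n)|.\]
Put $s_i=(q_i,q_1\cdots q_{i-1})$. A prime dividing exactly $j\geq2$ of the $q_i$ divides $j-1\geq j/2$ of the $s_i$. Thus $\prod s_i\geq(\prod q_i)^{1/2}\geq Y^k$, and the inner sum is at most
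\[Y^{-kc}\sum_{q_1,\dots,q_{2k}\leq A}\ \prod_{i=1}^{2k}s_i^c\,|G_{q_i}(n)|.\]
Sum over $q_{2k},\dots,q_1$ in turn. Given $q_1,\dots,q_{i-1}$, there are $O(N^\eps)$ possibilities for $s_i$, and by \eqref{eqn:spread} each contributes $O(N^\eps)$ to the sum over $q_i$. This proves \eqref{eqn:moment}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat a moiety $E$, and the missing integers $n\in(N,2N]$ of one parity. Take the random lattice of Proposition~\ref{prop:family}. If $n$ is missing, then $\rep(n)=0$.

By Proposition~\ref{prop:family}(ii), we may apply Proposition~\ref{prop:tail} with $c=(\delta'-1)/2$. Together with Proposition~\ref{prop:family}(iii), it shows that $\sing(n)\gg1/\log N$ for all but $O(N^{1+\eps}A^{1-\delta'})$ of the integers under consideration. By Theorem~\ref{thm:variance} and Proposition~\ref{prop:family}(i), the number of remaining missing integers is
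\[\ll(\log N)^2\sum_{N<n\leq2N}|\rep(n)-\sing(n)|^2\ll N^{1+\eps}X^{27}A^{1-\delta'}=N^{1-\frac{\delta'-1}6+108\nu+\eps}.\]
Take $\delta'$ close to $\delta$, and $\nu$ small.
\end{proof}

\section{Apollonian circle packings}\label{sec:apollonian}

Now let $\om=i$, $D=4$ and $\kappa=1$. The quadruples of an Apollonian packing satisfy the Descartes equation
\[(a+b+d-c)^2=4(ab+ad+bd).\]
The swap $S_j$ replaces the $j$th entry by twice the sum of the other three, minus itself. The swap group has exponent $\delta_{\mathrm{Ap}}$ by \cite{Sul}, and a primitive quadruple has exactly two odd entries \cite{GLMWY}. We allow all reorderings, and regard every quadruple as being in standard position.

\begin{proof}[Proof of Theorem~\ref{thm:apollonian}]
The proof of Theorem~\ref{thm:main} used properties special to Eisenstein packings only in Proposition~\ref{prop:tangent}, Lemma~\ref{lem:cone}, the choice of $\Pi$, and Lemma~\ref{lem:twothree}. We supply their analogues. Let $E$ be the whole packing, and fix an admissible class $n_0$ modulo $24$ in place of a parity.

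For Proposition~\ref{prop:tangent}, we use the form $f_v=[a+d,a+b+d-c,a+b]$ of \cite{GLMWY,Sar}, which has discriminant $-4a^2$. An odd prime dividing its coefficients would divide $a$, and hence $v$. If $2$ divided them, then $a,b,d$ would have the same parity. So $f_v$ is primitive, and corresponds to an invertible ideal $\mathfrak a$ of the order of conductor $a$ \cite[Theorem 7.7]{Cox}. As $\OO$ has class number one, we may scale $\mathfrak a$ so that $\mathfrak a\OO=\OO$. After conjugating if necessary to fix the orientation, this gives (i). The substitutions taking $(x,y)$ to $(x,-y)$, $(y,x)$ and $(x+y,-y)$ generate $\GL(2,\ZZ)$. They correspond to $S_3$, the exchange of $b$ and $d$, and the exchange of $b$ and $c$. Part (ii) follows as before, using a matrix with first column $x,y$.

For Lemma~\ref{lem:cone}, take $\cone=\{a,b,c>0,\ d>a+b+c\}$. For $j=1,2,3$, let $M_j$ be $S_j$ followed by the exchange of the $j$th and fourth entries. These maps preserve $\cone$ and increase $|v|$. The largest of the first three entries of $vM_j$ is the $j$th, so the images are disjoint. Three mutually tangent circles of positive curvature, together with the larger root $d$ of the Descartes equation, give $v_0\in\cone$. Up to a final reordering, the words are exactly the reduced products of swaps that do not begin with $S_4$. This gives (iii).

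Every element of the swap group is congruent modulo $24$ to a reduced product that does not begin with $S_4$, since we may prefix a power of $S_1S_2$ that is trivial modulo $24$. Such products keep the entries of a vector in $\cone$ positive. We can therefore choose $\Pi$ from a fixed finite set of such products followed by reorderings, so that $a_0>0$ and $a_0\equiv n_0\pmod{24}$. Finiteness of this set is all that \eqref{eqn:domination} and the bound $a\leq A$ require.

Finally, by drawing the same $m$ six times, we have $a_6\equiv a_0\pmod{p^*}$ with positive probability. Since $3\nmid D$, every density at $3$ is constant on classes modulo $3$. Hence $\pi_2(n)$ and $\pi_3(n)$ are positive for $n\equiv n_0\pmod{24}$, which replaces Lemma~\ref{lem:twothree}.

The rest of the proof is unchanged. The exponent $19/20$ follows from $\delta_{\mathrm{Ap}}>1.3$.
\end{proof}

\end{document}
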